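\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\indeg}{\mathrm{indeg}}

\title{Deterministic $(\Delta+1)$-Edge-Coloring in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider deterministic edge-coloring of simple graphs with $n$ vertices, $m$ edges, maximum degree $\Delta$ and arboricity $\alpha$. By Vizing's theorem, $\Delta+1$ colors always suffice. Elkin and Khuzman~\cite{EK24} obtained $\Delta+\varepsilon\alpha$ colors in $O(m\cdot\varepsilon^{-7}\cdot\log n)$ deterministic time. Assadi et al.\ then reached $\Delta+1$ colors in near-linear randomized time~\cite{ABB25}, and in $m\cdot 2^{O(\sqrt{\log\Delta})}\cdot\log n$ deterministic time~\cite{ABB26}. It remained open whether $\Delta+1$ colors can be reached in near-linear time without randomness. We show that they can: our deterministic $(\Delta+1)$-edge-coloring algorithm runs in $O(m\cdot\log^2\alpha\cdot\log n)$ time, which is $O(m\cdot\log^3 n)$ on every graph.

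We also obtain a deterministic $(\Delta+\varepsilon\alpha)$-edge-coloring in $O(m\cdot\log^2\varepsilon^{-1}\cdot\log n)$ time. When $\Delta\geq 224\alpha$, we compute an optimal $\Delta$-edge-coloring in $O(m\cdot\log\alpha)$ deterministic time.

Our main tool is \emph{cover halving}. Instead of flipping long alternating paths, we slide uncolored edges along them until they meet a small hitting set. In near-linear time this halves the volume of a vertex cover of the uncolored edges.
\end{abstract}

\section{Introduction}
\subsection{General Graphs}

A \emph{$k$-edge-coloring} of a graph $G=(V,E)$ gives each edge one of $k$ colors, so that edges with a common endpoint get different colors. Let $G$ be simple, with $n$ vertices, $m$ edges and maximum degree $\Delta$. At least $\Delta$ colors are needed, and Vizing~\cite{Viz64} proved that $\Delta+1$ are enough. Deciding between the two values is NP-hard~\cite{Hol81}, so $\Delta+1$ is the natural target for a fast algorithm.

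Vizing's proof yields running time $O(m\cdot n)$. For about forty years the best bound was $\tilde O(m\cdot\min\{\Delta,\sqrt n\})$~\cite{Arj82,GNK85,Sin19}.\footnote{The notation $\tilde O$ hides factors polylogarithmic in $n$, and \emph{near-linear} means $\tilde O(m)$.} A series of randomized improvements~\cite{Ass24,BCC24,BCSZ24} led to the algorithm of Assadi, Behnezhad, Bhattacharya, Costa, Solomon and Zhang~\cite{ABB25}, which takes $O(m\cdot\log\Delta)$ time with high probability.

Deterministic algorithms have so far paid either in colors or in time. Elkin and Khuzman~\cite{EK24} use $(1+\varepsilon)\Delta$ colors and $O(m\cdot\varepsilon^{-1}\cdot\log n)$ time. Assadi et al.~\cite{ABB26} use $\Delta+1$ colors and $m\cdot2^{O(\sqrt{\log\Delta})}\cdot\log n$ time. To our knowledge, this is the best previous deterministic bound for $\Delta+1$ colors in general graphs.

We give a deterministic $(\Delta+1)$-edge-coloring algorithm with running time $O(m\cdot\log^2\Delta\cdot\log n)$ (Theorem~\ref{thm:general}). Table~\ref{tab:general} compares it with earlier work. It is slower than the randomized algorithm of~\cite{ABB25} by a factor of $O(\log\Delta\cdot\log n)$, and we leave open whether this factor can be removed.

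\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Colors & Running Time & Type\\
\hline
\cite{GNK85,Sin19} & $\Delta+1$ & $O(m\cdot\min\{\Delta\log n,\sqrt n\})$ & Deterministic\\
\hline
\cite{EK24} & $(1+\varepsilon)\Delta$ & $O(m\cdot\varepsilon^{-1}\cdot\log n)$ & Deterministic\\
\hline
\cite{ABB25} & $\Delta+1$ & $O(m\cdot\log\Delta)$ & Randomized\\
\hline
\cite{ABB26} & $\Delta+1$ & $m\cdot2^{O(\sqrt{\log\Delta})}\cdot\log n$ & Deterministic\\
\hline
\textbf{New} & $\Delta+1$ & $O(m\cdot\log^2\Delta\cdot\log n)$ & Deterministic\\
\hline
\textbf{New} & $(1+\varepsilon)\Delta$ & $O(m\cdot\log^2\varepsilon^{-1}\cdot\log n)$ & Deterministic\\
\hline
\end{tabular}
\caption{Edge-coloring algorithms for general simple graphs.}
\label{tab:general}
\end{table}

\subsection{Graphs with Bounded Arboricity}

The \emph{arboricity} $\alpha$ of $G$ is the least number of forests that cover its edges. It is at most $\Delta$, and may be far smaller. Bhattacharya et al.~\cite{BCPS23} compute a $(\Delta+1)$-edge-coloring in $O(m\cdot\alpha\cdot\log n)$ expected time. Kowalik~\cite{Kow24} does so deterministically in $O(m\cdot\alpha^7\cdot\log n)$ time, and needs only $\Delta$ colors when $\Delta\geq4\alpha$. The deterministic algorithms that stay near-linear for all $\alpha$ have a surplus proportional to $\alpha$, up to polylogarithmic factors. Christiansen et al.~\cite{CRV23} use $\Delta+2\alpha-2$ colors. The main theorem of~\cite{EK24} gives $\Delta+\varepsilon\alpha$ colors in $O(m\cdot\varepsilon^{-7}\cdot\log n)$ time.

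We reduce the surplus to one color, in $O(m\cdot\log^2\alpha\cdot\log n)$ deterministic time. We also replace the factor $\varepsilon^{-7}$ by $\log^2\varepsilon^{-1}$ over the whole range $1/\alpha\leq\varepsilon<1$ (Theorem~\ref{thm:tradeoff}). When $\Delta\geq224\alpha$, we use exactly $\Delta$ colors and $O(m\cdot\log\alpha)$ time, which is linear for bounded arboricity (Theorem~\ref{thm:sparse}). See Table~\ref{tab:arb}.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Colors & Running Time & Condition\\
\hline
\cite{CRV23} & $\Delta+2\alpha-2$ & $O(m\cdot\log\Delta)$ & \\
\hline
\cite{EK24} & $\Delta+\varepsilon\alpha$ & $O(m\cdot\varepsilon^{-7}\cdot\log n)$ & $\varepsilon\geq1/\alpha$\\
\hline
\cite{Kow24} & $\Delta+1$ & $O(m\cdot\alpha^7\cdot\log n)$ & \\
\hline
\cite{Kow24} & $\Delta$ & $O(m\cdot\alpha^7\cdot\log n)$ & $\Delta\geq4\alpha$\\
\hline
\textbf{New} & $\Delta+\varepsilon\alpha$ & $O(m\cdot\log^2\varepsilon^{-1}\cdot\log n)$ & $\varepsilon\geq1/\alpha$\\
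\hline
\textbf{New} & $\Delta+1$ & $O(m\cdot\log^2\alpha\cdot\log n)$ & \\
\hline
\textbf{New} & $\Delta$ & $O(m\cdot\log\alpha)$ & $\Delta\geq224\alpha$\\
\hline
\end{tabular}
\caption{Deterministic edge-coloring algorithms for graphs of arboricity $\alpha$.}
\label{tab:arb}
\end{table}

\subsection{Technical Overview}

Suppose that $G$ is nearly regular, and that its $\lambda$ uncolored edges form $h$ stars with $t$ edges each. We call the centers of the stars \emph{hubs}. The usual way to color an edge $uw$ is to pick a color $a$ missing at $u$ and a color $b$ missing at $w$, and to flip the $(a,b)$-alternating path that starts at $w$. A hub misses at least $t$ colors. One can therefore hope that a single partition of the palette into pairs $\{a,b\}$ serves a $t/\Delta$ fraction of the uncolored edges. The paths of such a batch do not cross on edges. Still, flipping all of them may cost $\Theta(m)$, which is too much when $t\ll\Delta$.

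We follow each path for only about $\ell=Pm/\lambda$ steps, where $P=\Theta(\log\Delta)$. If it ends, we flip it. The other paths are long, so some set of $O(n/\ell)$ vertices meets half of them. We slide the corresponding uncolored edges along their paths until they touch this set, and leave them there. About $\Delta/t$ batches handle a constant fraction of the uncolored edges. They take $O(\lambda\ell)=O(Pm)$ time in total, and the number of vertices they select is
\[
O\left(\frac{\Delta}{t}\cdot\frac{n}{\ell}\right)=O\left(\frac hP\right).
\]
Repeating this, we move all edges that remain uncolored to $h/2$ new hubs. Progress is thus measured by the size of a \emph{vertex cover} of the uncolored edges, and it is made even if every path that we inspect is long. After $O(\log n)$ halvings the cover is empty.

Two difficulties arise. First, the path from $w$ may end at $u$. Vizing fans overcome this, but rotating one fan can spoil other fans and the paths already in the batch. We therefore build a batch one pair of colors at a time, and show that a fan that runs into a stored path also makes progress. Second, many leaves of one star may miss the same color, and then a batch serves only one of them. We store such edges in pairs, and spread the colors of the pairs by degree-splitting.

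Growing the fans is affordable only if $h=\tilde O(n/\Delta)$. To reach this state, we delete that many vertices so as to lower the maximum degree by three, split the rest into two halves, and recurse.

For sparse graphs, we strengthen the two-way degree-splitting of~\cite{EK24} so that the degree bounds of the two parts add up to exactly $\Delta$. We hold back one forest, and use its edges to correct the rounding errors.

\subsection{Related Work}

Several of our ingredients come from earlier work. Bhattacharya et al.~\cite{BCC24} arranged the uncolored edges in a few stars and exploited the many colors missing at their centers. The count in Claim~\ref{cl:color} follows theirs. The recursion that deletes $\tilde O(n/\Delta)$ vertices before each split appears in the parallel algorithm of Giliberti, Hajiaghayi and Yun~\cite{GHY26}, which has depth $\tilde O(\min\{\Delta,\sqrt n\})$ on $O(n^3\Delta)$ processors. They also use the two stopping points of a cyclic fan, as we do in Claim~\ref{cl:good}. Building on Fineman and Mohammadi~\cite{FM26}, they spread missing colors by flips on disjoint pairs of colors, which is close to Section~\ref{sec:spread}.

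Our forks are essentially the u-fans of Gabow et al.~\cite{GNK85}. The idea of processing together the fans whose centers miss one color, and of profiting from their intersections, is from~\cite{GNK85,ABB25}. Uncolored edges are moved along truncated alternating paths in~\cite{DHZ19,ABB25}, among others. What is new here is the repeated shrinking of the cover, and the batching that makes it deterministic and fast.

Partitions of a sparse graph whose maximum degrees add up to $\Delta$ were used by Zhou et al.~\cite{ZNN96} and Kowalik~\cite{Kow24} to reduce $\Delta$ to $O(\alpha)$. Our partition also reduces the arboricity to a constant. Bipartite graphs can be $\Delta$-edge-colored deterministically in $O(m\cdot\log\Delta)$ time~\cite{COS01}.

\subsection{Structure of the Paper}

Section~\ref{sec:prelim} defines the basic recoloring operations. Section~\ref{sec:general} develops cover halving and the algorithm for general graphs. Section~\ref{sec:arb} contains the arboricity-dependent results. A standard proof and the data structures are given in Appendices~\ref{app:split} and~\ref{app:ds}.

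\section{Preliminaries}\label{sec:prelim}

Graphs are simple unless stated otherwise. Isolated vertices are discarded from the input and from every subgraph on which we recurse. Logarithms are to base 2, and inside asymptotic bounds they are taken to be at least 1. The \emph{volume} of $X\subseteq V$ is $\vol(X)=\sum_{v\in X}\deg(v)$. The set $X$ \emph{covers} a set of edges if each of them has an endpoint in $X$.

We work on a RAM with $O(\log n)$-bit words. We use one table with $O(n\Delta)$ entries, which needs no initialization. Replacing it by search trees gives near-linear space, at the cost of one more factor of $\log\Delta$ in time (see Appendix~\ref{app:ds}).

A \emph{partial $K$-edge-coloring} colors some of the edges properly with colors from $\{1,\dots,K\}$. A color $c$ is \emph{missing} at $v$ if no edge at $v$ has it. In this case we call the pair $(v,c)$ a \emph{slot}. For colors $a\neq b$, the components of the spanning subgraph formed by the edges colored $a$ or $b$ are paths and cycles, called \emph{$(a,b)$-components}. A vertex that misses $a$ or $b$ is an end of its component. \emph{Flipping} a component exchanges $a$ and $b$ on it. This keeps the coloring proper, and changes slots only at the ends of the component.

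Suppose that $xy$ is uncolored, and that $yz$ has a color $c$ that is missing at $x$. A \emph{shift} uncolors $yz$ and colors $xy$ with $c$. It destroys the slot $(x,c)$, creates the slot $(z,c)$, and changes no other slot. We view it as moving one uncolored edge from $xy$ to $yz$. We use two kinds of sequences of shifts.

\begin{definition}[Fan]
A \emph{fan} with center $u$ consists of distinct edges $uv_0,\dots,uv_r$ and slots $(v_i,c_i)$, $0\leq i<r$, such that $uv_0$ is uncolored and $uv_{i+1}$ has color $c_i$. The vertices $v_i$ are its \emph{leaves}. \emph{Rotating the fan to $v_j$} moves the uncolored edge to $uv_j$ by $j$ shifts.
\end{definition}

This rotation destroys only the slots $(v_i,c_i)$ with $i<j$.

\begin{definition}[Track]
A \emph{track} of length $\ell$ with colors $a,b$ is a simple path $p_{-1},p_0,\dots,p_\ell$ with the following properties. The edge $p_{-1}p_0$ is uncolored, the pairs $(p_{-1},a)$ and $(p_0,b)$ are slots, and $p_{k-1}p_k$ has color $\gamma_k$ for $1\leq k\leq\ell$. Here $\gamma_k=a$ for odd $k$, and $\gamma_k=b$ for even $k$. \emph{Sliding to position $k$}, for $0\le k\le\ell$, moves the uncolored edge to $p_{k-1}p_k$ by $k$ shifts.
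\end{definition}

By induction on $k$, these shifts are legal, and after them
\begin{equation}\label{eq:slide}
p_{k-1}\text{ misses }\gamma_{k+1}\qquad\text{and}\qquad p_k\text{ misses }\gamma_k .
\end{equation}
Among the slots that existed before, a slide can destroy only the two slots of the track.

The next lemma is standard, and we prove it in Appendix~\ref{app:split}.

\begin{lemma}[Degree-splitting]\label{lem:split}
The edges of a multigraph can be partitioned into two parts in linear time, so that every vertex $v$ has degree between $\deg(v)/2-1$ and $\deg(v)/2+1$ in each part. Loops are allowed, and count twice.
\end{lemma}

\begin{lemma}[Hitting set]\label{lem:hit}
Given $p\geq1$ subsets of $V$, each with at least $\ell$ vertices, one can find a set $X$ with $\vol(X)\leq4m/\ell$ that meets at least $p/2$ of them. The time is linear in their total size.
\end{lemma}

\begin{proof}
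Scan the vertices that occur in the sets. Add $x$ to $X$ if it lies in at least $\deg(x)\cdot p\ell/(4m)$ sets that are not yet hit. Each set is hit for the first time only once, so $\vol(X)\cdot p\ell/(4m)\leq p$. At the end, every vertex $x$ lies in fewer than $\deg(x)\cdot p\ell/(4m)$ sets that are not hit. These sets therefore have total size at most $p\ell/2$, and there are at most $p/2$ of them. For the time bound, keep a counter for each vertex, and decrement the counters of a set when it is first hit.
\end{proof}

\section{Efficient $(\Delta+1)$-Edge-Coloring}\label{sec:general}

\subsection{The Cover-Halving Problem}\label{sec:problem}

In Sections~\ref{sec:problem}--\ref{sec:halve} we fix a graph $G$ and a palette size $K$ with $\Delta(G)<K\leq m$. We write $L=\lceil\log K\rceil$.

\medskip
\textbf{The Cover-Halving Problem.} We are given a partial $K$-edge-coloring, and a non-empty set $H$ of volume $S$ that covers its uncolored edges. We need to compute a partial $K$-edge-coloring, and a set $H'$ of volume at most $S/2$ that covers its uncolored edges.
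\medskip

We solve this problem in $O(KSL+mL^2)$ time. The vertices of $H$ are called \emph{hubs}. The set $H'$ starts empty and only grows. At all times, each uncolored edge is either active or parked. An \emph{active} edge has a designated endpoint in $H$, called its hub, and its other endpoint is its \emph{leaf}. A \emph{parked} edge has an endpoint in $H'$ and is never moved again. Initially all uncolored edges are active. An active edge is \emph{retired} when it is colored or parked. Active edges may move, but no new ones are created, so there are always at most $S$ of them.

\begin{definition}[Fork]
A \emph{fork} of color $c$ consists of two active edges $uv,uv'$ with the same hub $u$, and the slots $(v,c)$ and $(v',c)$. Forks are \emph{disjoint} if they share no edge and no slot. A family of disjoint forks is \emph{spread} if forks with the same hub have different colors.
\end{definition}

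\subsection{Procedure \textsc{Sweep}}\label{sec:sweep}

Procedure \textsc{Sweep} receives a parameter $P\geq1$ and a \emph{pool} of $\lambda\geq1$ \emph{items}. In \emph{edge mode} the items are active edges, and the procedure retires or puts into forks a constant fraction of them. In \emph{fork mode} the items form a spread family of forks, and the procedure retires $\Omega(\lambda)$ edges. In both modes $\lambda\leq S$. We set
\[
\tau=\frac{\lambda^2}{2^{13}S},\qquad \ell=\left\lceil\frac{2^{16}Pm}{\lambda}\right\rceil .
\]

Besides the pool, the procedure keeps a family of \emph{output forks} and a set of \emph{frozen} edges, both initially empty. The three collections consist of distinct active edges. Each frozen edge is the uncolored edge of a stored track of length $\ell$. Every fork, in the pool or in the output, \emph{reserves} its two slots. Every frozen edge reserves the two slots of its track. We maintain the following invariant:
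\begin{quote}
$(*)$ The reserved slots exist and are distinct, and the stored tracks are valid and pairwise edge-disjoint.
\end{quote}
To \emph{drop} a fork or a frozen edge is to remove it from its collection and cancel its reservations. Its edges stay active, but the procedure makes no further use of them in later rounds.

A slot that is not reserved is \emph{available}. A vertex $v$ with $j$ uncolored edges has $K-\deg(v)+j$ slots, and each of these edges reserves at most one of them. Hence \emph{every vertex has an available slot}. Let $f_u$ be the number of pool items with hub $u$. These items reserve nothing at $u$, so $u$ has at least $K-\deg(u)+f_u$ available slots.

A hub $u$ is \emph{rich} if $f_u\geq\deg(u)\cdot\lambda/(4S)$. For a color $a$, let $H_a$ be the set of rich hubs $u$ for which $(u,a)$ is an available slot, and let $N_a=\sum_{u\in H_a}f_u$. Let $Z$ be the number of frozen edges, and let $Z_a$ be the number of those whose track has $a$ as one of its two colors. The procedure is given in Algorithm~\ref{alg:sweep}.

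\begin{algorithm}
\caption{Procedure \textsc{Sweep}}\label{alg:sweep}
\begin{algorithmic}[1]
\While{the pool has at least $\lambda/2$ items}
  \State choose a color $a$ with $N_a>96KZ_a+192Z$\label{line:choose}
  \State \textsc{Round}$(a)$
  \While{$Z\geq\tau$}
    \State apply Lemma~\ref{lem:hit} to the sets $\{p_1,\dots,p_\ell\}$ of the $Z$ tracks, and add the result $X$ to $H'$\label{line:hit}
    \For{each track with a vertex $p_k\in X$, $k\geq1$}
      \State slide its edge to position $k$, unfreeze it and park it
    \EndFor
  \EndWhile
\EndWhile
\State \textbf{return} the output forks
\end{algorithmic}
\end{algorithm}

We now describe Procedure \textsc{Round}$(a)$. Within it, $H_a$ and $N=N_a$ keep the values that they had at its start. A \emph{success} is the coloring of an active edge, the creation of an output fork, or the freezing of an edge. Each success uses edges of one or two pool items, and these items leave the pool. If coloring an edge, or the flip made for it, destroys a slot reserved by another fork or frozen edge, then that fork or frozen edge is dropped.

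\paragraph{Stage 1: classifying the items.}
Drop the $Z_a$ frozen edges whose tracks use the color $a$. We then classify the $N$ items whose hubs are in $H_a$.

In fork mode, an item is \emph{direct} if one of its leaves misses $a$. Otherwise it is \emph{closed}, and its \emph{label} is its color.

In edge mode, we visit the hubs $u\in H_a$ one at a time. Some vertices become \emph{marked}; at the start of the round none is. During the visit of $u$ we grow a fan from each of its pool edges $uv_0$ in turn, without rotating it yet. On reaching a leaf $v_i$, we apply the first of the following rules that fits.
\begin{enumerate}
\item[(R1)] If $v_i$ misses $a$, stop. The item is \emph{direct}.
\item[(R2)] If $v_i$ is marked, stop. The item is \emph{touching}.
\end{enumerate}
If neither fits, we \emph{choose} an available slot $(v_i,c_i)$ and go on.
\begin{enumerate}
\item[(R3)] If $c_i=c_j$ for some $j<i$, stop. The item is \emph{closed}.
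\item[(R4)] If $u$ misses $c_i$, rotate the fan to $v_i$ and color $uv_i$ with $c_i$.
\item[(R5)] If an earlier fan of this visit chose a slot $(v',c_i)$, rotate that fan to $v'$ and the current fan to $v_i$. The edges $uv'$ and $uv_i$ become an output fork of color $c_i$.
\item[(R6)] If the edge of color $c_i$ at $u$ is an edge $p_{k-1}p_k$ of a stored track, rotate the fan to $v_i$. Note that $\gamma_k=c_i$. There are two cases, and both use~\eqref{eq:slide}.
  \begin{itemize}
  \item If $u=p_k$, slide to position $k$. Now $u$ misses $c_i$, and we color $uv_i$ with $c_i$. The edge that slid gets the hub $u$ and is dropped.
  \item If $u=p_{k-1}$, slide to position $k-1$. Now $up_{k-2}$ is uncolored and $p_{k-2}$ misses $c_i$. This edge is unfrozen and gets the hub $u$. Together with $uv_i$, it becomes an output fork of color $c_i$.
  \end{itemize}
\item[(R7)] Otherwise, let $uv_{i+1}$ be the edge of color $c_i$ at $u$, and continue with $v_{i+1}$.
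\end{enumerate}
If one of (R4)--(R6) is applied, the visit ends at once, and \emph{all} the items that $u$ had are classified as \emph{paid}. If instead all the fans of $u$ stop by (R1)--(R3), we treat them as follows.
\begin{itemize}
\item A direct fan is rotated to its last leaf.
\item A closed fan is rotated to $v_j$. The remaining fan $uv_j,\dots,uv_i$, with the slots $(v_j,c_j),\dots,(v_i,c_i)$, is called a \emph{wheel}. The item temporarily reserves $(v_j,c_j)$, and the wheel marks $v_{j+1},\dots,v_i$.
\item A touching fan is rotated to its last leaf $w$. If this is the first touching item at $w$, it temporarily reserves the slot at $w$ of the wheel that marked $w$. Otherwise it temporarily reserves any available slot at $w$.
\end{itemize}
The \emph{label} of a closed or touching item is the color of the slot that it reserved. After the last visit, we cancel the temporary reservations and remember the labels.

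\paragraph{Stage 2: choosing a second color.}
Take a largest of the four classes (paid, direct, touching, closed). It has at least $N/4$ items.

If it is the paid class, the round ends. If it is the direct class, then each of its items has an edge with $a$ missing at both ends. We take one such edge per item, color a maximal matching of these edges with $a$, and end the round.

Otherwise, let $n_c$ be the number of items of this class with label $c$. Choose a color $b$ that maximizes $n_b-12Z_b$, and drop the $Z_b$ frozen edges whose tracks use $b$. For a vertex $w$ that misses $b$ but not $a$, let $Q(w)$ be its $(a,b)$-component. We call $Q(w)$ \emph{short} if it has at most $2\ell$ edges. An active edge $uw$ with hub $u\in H_a$ is \emph{good} if $w$ misses $b$ but not $a$, and $Q(w)$ is not a short path that ends at $u$. We obtain one good edge for each of the $n_b$ items, as follows.
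\begin{itemize}
\item \emph{Closed items in fork mode.} Take a good edge of the fork.
\item \emph{Closed items in edge mode.} If $uv_j$ is good, take it. Otherwise rotate the wheel to $v_i$ and take $uv_i$.
\item \emph{Touching items.} For each of the $n_b$ items that was the first one at its leaf $w$, rotate the wheel that marked $w$ to $w$. After all these rotations, take a good pool edge with leaf $w$, for each of the $n_b$ leaves $w$.
\end{itemize}

\paragraph{Stage 3: using the good edges.}
While two of the good edges taken have the same hub, turn them into an output fork of color $b$. Say that two remaining good edges $uw$ and $u'w'$ \emph{conflict} if $Q(w)$ is short and ends at $u'$ or $w'$, or vice versa. Greedily select a maximal conflict-free subset of the remaining good edges. For each selected edge $uw$ with a short $Q(w)$, flip $Q(w)$ and color $uw$ with $a$. Freeze every other selected edge $uw$, with the track formed by $uw$ and the first $\ell$ edges of $Q(w)$. Here all the paths $Q(w)$ refer to the coloring at the start of Stage~3.

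\subsection{Analysis of Procedure \textsc{Sweep}}

We first check that the procedure is well defined and preserves $(*)$.

\begin{claim}[Choice of the first color]\label{cl:color}
A color $a$ as in line~\ref{line:choose} of Algorithm~\ref{alg:sweep} exists.
\end{claim}

\begin{proof}
Let $\rho=\lambda/(4S)\leq1$. The hubs that are not rich have at most $\rho S=\lambda/4$ items, so the rich hubs have at least $\lambda/4$. A rich hub $u$ has at least $K-\deg(u)+\rho\deg(u)\geq\rho K$ available slots. At this line $Z<\tau$, and always $\sum_aZ_a=2Z$. Hence
\[
\sum_aN_a\geq\frac{\rho K\lambda}{4}=512K\tau>384KZ=\sum_a(96KZ_a+192Z).\qedhere
\]
\end{proof}

\begin{claim}[Stage 1]\label{cl:scan}
In edge mode, Stage~1 is legal and preserves $(*)$. The fans of a hub $u$ have at most $\deg(u)$ edges in total. At the end of the stage:
\begin{enumerate}
\item[(i)] The slot $(u,a)$ is available for every $u\in H_a$. No leaf of a wheel or of a touching item misses $a$.
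\item[(ii)] The edges and slots of every wheel are unchanged. Its edges lie on no track, and its slots are available. Different wheels share no edge and no slot.
\item[(iii)] The slots that were temporarily reserved are distinct and available.
\end{enumerate}
\end{claim}

\begin{proof}
Rule (R7) enters an edge only when its color is chosen for the first time in the visit. So the fans of $u$ are edge-disjoint. Since $G$ is simple, all their leaves are distinct. They contain no edge of a track, and they use only available slots. Hence they can be rotated independently of each other and of the slide in (R6), without harming any track or reserved slot. By $(*)$, that slide harms no other track or reserved slot. The only other reserved slot that can be destroyed is $(u,c_i)$ in (R4), and then its owner is dropped.

By (R1), every chosen color differs from $a$. Also, the tracks that use $a$ were dropped. So no edge gains or loses the color $a$, and no slot of color $a$ becomes reserved. This proves (i).

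Consider a wheel. Its edges lie on no track, by (R6). They lie in no fan of another hub of $H_a$, since such a hub misses $a$ and the leaves of the wheel do not. So these edges do not change. The first slot of the wheel is reserved, and its other slots are at marked vertices. So no later fan chooses any of its slots. Apart from chosen slots, the slots destroyed or given to forks in this stage are slots of a sliding track, slots created by its slide, and the slot $(u,c_i)$ in (R4), where $u$ misses $a$. None of them belongs to a wheel. In particular, the first touching item at a marked vertex finds the slot of the wheel available. This proves (ii). The same list of destroyed slots contains no temporarily reserved slot, which proves (iii).
\end{proof}

No edge is frozen before Stage~3. So when $b$ is chosen we still have $Z<N/192$, and $\sum_c(n_c-12Z_c)\geq N/4-24Z\geq N/8$. Therefore
\begin{equation}\label{eq:b}
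n_b\geq12Z_b+\frac{N}{8K}.
\end{equation}
In particular $n_b>0$, and so $b\neq a$.

\begin{claim}[Stage 2]\label{cl:good}
Stage~2 preserves $(*)$. If it chooses a color $b$, then it yields $n_b$ good edges $uw$ that belong to distinct pool items and have distinct leaves. The slots $(u,a)$ and $(w,b)$ of such an edge are reserved by nothing outside its own item.
\end{claim}

\begin{proof}
In the direct case only uncolored edges change, and the owners of destroyed slots are dropped. By Claim~\ref{cl:scan}(ii), wheels can be rotated independently of each other without violating $(*)$. It remains to check the three cases.

\emph{Closed items in fork mode.} The hub $u$ misses $a$, so it is an end of its $(a,b)$-component. Both leaves of the fork miss $b$, so at most one of them lies in that component. The edge to the other leaf is good. Disjoint forks of color $b$ have distinct leaves.

\emph{Closed items in edge mode.} Here $c_j=c_i=b$. If $uv_j$ is not good, then $Q(v_j)$ is a path with ends $v_j$ and $u$. It contains the edge $uv_{j+1}$, whose color is $b$. It does not contain $v_i$, which misses $b$ and is not one of its ends. Among the edges colored $a$ or $b$, the rotation only replaces $uv_{j+1}$ by $uv_j$. This change takes place within the vertex set of $Q(v_j)$, so all other $(a,b)$-components stay the same. Hence $uv_i$ is good. The first and last leaves of the other wheels with label $b$ are distinct from $v_j$ and $v_i$, since wheels share no slot. They too lie outside $Q(v_j)$, and are unaffected.

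\emph{Touching items.} By Claim~\ref{cl:scan}(iii), the $n_b$ leaves are distinct. The colors $c_{j+1},\dots,c_i$ at the marked leaves of a wheel are distinct, so each wheel is rotated at most once. Its rotation destroys its first slot, which no touching item reserved, and slots of colors other than $b$. So all $n_b$ slots $(w,b)$ survive. Each of these vertices $w$ is now the leaf of two pool edges with different hubs in $H_a$. One is the touching item with label $b$. The other is the item of the rotated wheel, or the first touching item at $w$. The path $Q(w)$ ends in at most one of the two hubs, so one of the two edges is good.
\end{proof}

\begin{claim}[Stage 3]\label{cl:finish}
Stage~3 is legal, preserves $(*)$, and has at least $n_b/3$ successes. In fork mode it creates no output fork.
\end{claim}

\begin{proof}
In fork mode the good edges have distinct hubs, because the pool is spread. In both modes, the good edges that are not put into forks have distinct hubs and distinct leaves. Their hubs miss $a$ and their leaves do not, so they form a matching. An edge $uw$ can conflict only with an edge that contains the other end of the component of $w$, or the other end of the component of $u$. So it has at most two conflicts, and at least a third of the matching is selected. Each fork uses two good edges. Hence there are at least $n_b/3$ successes.

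An endpoint of a selected edge misses $a$ or $b$, so it can lie on a path $Q(w)$ only as an end. The selected edges are good and conflict-free. Hence a flipped path $Q(w)$ contains no endpoint of a selected edge other than $w$. After the flips, $w$ and its hub both miss $a$, so $uw$ can be colored. The paths and slots of the edges to be frozen are untouched.

A new track is simple, since its hub could only be the far end of $Q(w)$, which has more than $2\ell$ edges. Two new tracks in one component start at its opposite ends, so they are edge-disjoint for the same reason. The older tracks use neither $a$ nor $b$.
\end{proof}

By $(*)$, the slides in the inner loop of Algorithm~\ref{alg:sweep} do not interfere with each other, and they preserve $(*)$ as well. We now measure the progress of one round. Time bounds refer to the data structures of Appendix~\ref{app:ds}.

\begin{lemma}[One round]\label{lem:round}
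Let $q$ be the number of successes in a round. Then $q\geq N/(24K)$, and in particular $q\geq1$. At most $2q$ items leave the pool, and at most $q/2$ frozen edges are dropped because their tracks use $a$ or $b$. The round takes $O(q\cdot(KS/\lambda+\ell))$ time.
\end{lemma}

\begin{proof}
A hub with paid items had a success, and had fewer than $K$ items. So $q\geq N/(4K)$ if the paid class is taken. If the direct class is taken, the maximal matching has at least $N/(8K)$ edges, as all degrees are below $K$. Otherwise $q\geq n_b/3\geq N/(24K)$, by Claim~\ref{cl:finish} and~\eqref{eq:b}. It follows that $Z_a<N/(96K)\leq q/4$. If $b$ is chosen, then also $Z_b\leq n_b/12\leq q/4$.

A coloring causes at most one drop. This is the owner of $(u,c_i)$ in (R4), the edge that slid in (R6), the owner of the slot of color $a$ at the leaf of a direct edge, or the owner of the slot at the far end of a flipped path. So a coloring removes at most two items from the pool. Creating a fork removes at most two, and freezing removes one.

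Choosing $a$ and $b$ takes $O(K+N)$ time. Growing and rotating fans takes $O(\vol(H_a))$ time. Since the hubs of $H_a$ are rich,
\[
N\leq\vol(H_a)\leq\frac{4SN}{\lambda}\leq\frac{96qKS}{\lambda}.
\]
There are $O(q)$ slides, flips, dropped tracks, and walks that test whether a path is short. Each takes $O(\ell)$ time. Finally, updating the counters takes $O(K)$ time for each item that leaves the pool, and $K\leq KS/\lambda$.
\end{proof}

The next lemma summarizes the procedure.

\begin{lemma}[Properties of Procedure \textsc{Sweep}]\label{lem:sweep}
Procedure \textsc{Sweep} takes $O(KS+Pm)$ time and increases $\vol(H')$ by at most $S/P$. It retires $R$ edges and returns $F$ disjoint forks, where $R+F\geq\lambda/48$. In fork mode, $F=0$. In edge mode, each hub has at most as many output forks as it had items.
\end{lemma}

\begin{proof}
Let $R$ and $F$ denote the current numbers of retired edges and output forks, and let $\Phi=3R+2F+Z$. Every success raises $\Phi$ by at least 1. Indeed, a coloring adds 3 and causes at most one drop, a new fork adds 2 and uses at most one frozen edge, and a freezing adds 1. By Lemma~\ref{lem:round}, a round with $q$ successes thus raises $\Phi$ by at least $q/2$. Parking a frozen edge also raises $\Phi$.

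Each success uses up an item of its own, so $\sum q\leq\lambda$, where the sum is over all rounds. In particular, the procedure terminates. At the end more than $\lambda/2$ items have left the pool, so $\sum q\geq\lambda/4$ and $\Phi\geq\lambda/8$. Also $Z<\tau\leq\lambda/16$. Hence $3R+2F\geq\lambda/16$, and $R+F\geq\lambda/48$. Output forks are created only in edge mode. Each uses a pool edge of its own hub, and pool edges never change their hubs.

At most $\lambda$ edges are ever frozen, and each execution of line~\ref{line:hit} leads to parking at least $Z/2\geq\tau/2$ of them. By Lemma~\ref{lem:hit}, the volume added to $H'$ is at most
\[
\frac{2\lambda}{\tau}\cdot\frac{4m}{\ell}\leq\frac{2^{14}S}{\lambda}\cdot\frac{4\lambda}{2^{16}P}=\frac SP .
\]
The inner loop takes $O(\ell)$ time per parked edge. The rounds take $O(KS+\lambda\ell)$ time by Lemma~\ref{lem:round}, and initialization takes $O(KS+m)$ time. Since $\lambda\ell=O(Pm)$, the time bound follows.
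\end{proof}

\subsection{Spreading the Forks}\label{sec:spread}

The forks returned in edge mode need not be spread. We repair this by flips, at the cost of a constant fraction of the forks. Let
\[
\kappa=\max\left\{1,\left\lfloor\frac{K}{2L}\right\rfloor\right\},\qquad\text{so that}\qquad\kappa\geq\frac{K}{4L}.
\]

\begin{lemma}[Procedure \textsc{Spread}]\label{lem:spread}
Suppose that we are given $F$ disjoint forks, at most $\kappa$ per hub. In $O(KS+mL)$ time we can change the coloring, keeping the same uncolored edges, and obtain a spread family of at least $F/5$ forks.
\end{lemma}

\begin{proof}
If $\kappa=1$, the family is already spread. So assume that $\kappa\leq K/(2L)$. Each of the $2F$ edges holds a slot at its leaf. The colors of these slots will change, but the slots will stay distinct. A \emph{group} consists of the edges with a given hub and a given slot color. Every group will have at least two edges, so a hub always has at most $\kappa$ groups.

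A group is \emph{large} if it has at least six edges, and then its \emph{weight} is its size. As soon as a group has at most five edges, it is \emph{small}. We fix its weight to be its size at that moment, keep two of its edges, and forget the others. The initial total weight is $2F$. We perform $L$ iterations, each with two steps.

\emph{Pairing the colors.} Identify the colors with $\mathbb Z_K$, and for $s\in\mathbb Z_K$ pair each color $c$ with $s-c$. A group of color $c$ is \emph{blocked} if its hub has a group of color $s-c$, possibly the same group. Each group is blocked for at most $\kappa$ values of $s$. So in $O(K+F\kappa)$ time we can find a value $s$ for which the blocked groups have weight at most $2F\kappa/K$. We discard these groups. For the remaining groups of any one hub, the sets $\{c,s-c\}$ have two elements each and are pairwise disjoint.

\emph{Splitting the large groups.} We fill the slots with dummy edges. For a small group of color $c$, join its two leaves by a dummy edge of color $c$. For each slot $(v,c)$ of a large group, join $v$ to a new vertex by a \emph{pendant} dummy edge of color $c$. The result is a properly colored multigraph. Consider its $(c,s-c)$-components, over all the pairs. They are edge-disjoint, and each contains at most two pendant edges.

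Form an auxiliary multigraph with a vertex for each large group. A component with two pendant edges gives an edge, or a loop, between their groups. A component with one pendant edge gives an edge from its group to a fresh vertex. The degree of a large group is then its size. Split the auxiliary multigraph by Lemma~\ref{lem:split}, flip the components of one part, and remove the dummy edges. The final colors of the dummy edges define the new slots, which are distinct because the coloring was proper.

The two slots of a small group still have a common color. A large group of size $x$ splits into groups of colors $c$ and $s-c$, whose sizes lie between $x/2-1\geq2$ and $x/2+1$. No two groups of a hub merge, since their pairs of colors were disjoint.

After $j$ iterations, a large group has at most $K/2^j+2$ edges. So after $L$ iterations all groups are small, and they form a spread family of forks. The discarded weight is at most $L\cdot2F\kappa/K\leq F$. Each remaining group has weight at most 5, so at least $F/5$ groups remain. The total time is $O(L\cdot(m+K+F\kappa))=O(mL+KS)$.
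\end{proof}

\subsection{Halving the Cover}\label{sec:halve}

Let $U$ be a non-empty set of active edges, with at most $\kappa$ edges per hub. Procedure \textsc{Retire}$(U)$ runs \textsc{Sweep} on $U$ in edge mode. If forks are returned, it applies \textsc{Spread} to them, and runs \textsc{Sweep} on the result in fork mode. Let $\delta=1/11520$.

\begin{corollary}[Properties of Procedure \textsc{Retire}]\label{cor:retire}
Procedure \textsc{Retire}$(U)$ retires at least $\delta|U|$ edges, increases $\vol(H')$ by at most $2S/P$, and takes $O(KS+(P+L)\cdot m)$ time.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:sweep}, the first sweep retires $R$ edges and returns $F$ forks, at most $\kappa$ per hub, with $R+F\geq|U|/48$. By Lemmas~\ref{lem:spread} and~\ref{lem:sweep}, the second sweep retires at least $F/240$ edges. In total at least $(R+F)/240\geq\delta|U|$ edges are retired. The other two bounds follow from the same lemmas.
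\end{proof}

Procedure \textsc{Halve-Cover} (Algorithm~\ref{alg:halve}) calls \textsc{Retire} with $P=264L/\delta$. In it, $t_u$ is the current number of active edges with hub $u$. To \emph{promote} a hub is to add it to $H'$ and park all its active edges.

\begin{algorithm}
\caption{Procedure \textsc{Halve-Cover}$(H)$}\label{alg:halve}
\begin{algorithmic}[1]
\State $H'\gets\emptyset$; make all uncolored edges active
\While{$\sum_{u\in H}\min\{t_u,\kappa\}\geq\kappa S/(8K)$}
  \State \textsc{Retire}$(U)$, where $U$ contains $\min\{t_u,\kappa\}$ active edges of each hub $u$
\EndWhile
\State promote every hub with $t_u>\kappa$\label{line:prom1}
\While{there are more than $S/(8K)$ active edges}
  \State \textsc{Retire}$(U)$, where $U$ is the set of all active edges
  \State promote every hub with $t_u>\kappa$\label{line:prom2}
\EndWhile
\State promote every hub with $t_u>0$\label{line:prom3}
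\State \textbf{return} $H'$
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Properties of Procedure \textsc{Halve-Cover}]\label{thm:halve}
Procedure \textsc{Halve-Cover} solves the cover-halving problem in $O(KSL+mL^2)$ time.
\end{theorem}

\begin{proof}
Each call of \textsc{Retire} gets at most $\kappa$ edges per hub. A call in the first loop retires at least $\delta\kappa S/(8K)\geq\delta S/(32L)$ edges, so this loop makes at most $32L/\delta$ calls. Let $T<\kappa S/(8K)$ be the value of $\sum_u\min\{t_u,\kappa\}$ when it ends. If line~\ref{line:prom1} promotes $j$ hubs, then $T-j\kappa$ active edges remain. Each call in the second loop retires at least a $\delta$ fraction of the active edges, so that loop makes at most $\lceil(\ln\kappa)/\delta\rceil\leq L/\delta$ calls. Thus there are at most $33L/\delta$ calls. By Corollary~\ref{cor:retire}, they take $O(KSL+mL^2)$ time, and add volume at most $(33L/\delta)\cdot2S/P=S/4$.

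Each promotion in line~\ref{line:prom2} retires more than $\kappa$ edges. So lines~\ref{line:prom1} and~\ref{line:prom2} together promote at most $j+(T-j\kappa)/\kappa<S/(8K)$ hubs. Line~\ref{line:prom3} promotes at most $S/(8K)$ more. All degrees are below $K$, so the promoted hubs have volume at most $S/4$. Hence $\vol(H')\leq S/2$. At the end no edge is active, so $H'$ covers all uncolored edges.
\end{proof}

\subsection{The Edge-Coloring Algorithm}

Theorem~\ref{thm:halve} gives time $O(mL^2)$ once $S=O(mL/K)$. We now show how to reach a cover of this volume.

\begin{lemma}[Lowering the maximum degree]\label{lem:lower}
Let $\Delta(G)<K$ and $K\geq8$. In $O(mL)$ time one can find a set $H_0$ of volume $O(mL/K)$ such that $\Delta(G-H_0)\leq K-4$.
\end{lemma}

\begin{proof}
Start with $H_0=\emptyset$, and do the following for $D=K-1,K-2,K-3$, in this order. At most $2m/D\leq4m/K$ vertices have degree $D$ in $G-H_0$. Consider their neighborhoods in $G-H_0$. Apply Lemma~\ref{lem:hit} $L$ times, each time to the neighborhoods not yet hit, and add the resulting sets to $H_0$. This adds volume at most $4mL/D\leq8mL/K$. At most $4m/K^2$ of the vertices have a neighborhood that is still not hit. Add these vertices to $H_0$ as well, which adds volume at most $4m/K$. Now $\Delta(G-H_0)<D$.
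\end{proof}

Procedure \textsc{Partial-Coloring} (Algorithm~\ref{alg:partial}) receives a graph $G$ and a palette of $K>\Delta(G)$ colors. In each call, $m$, $L$ and $\vol$ refer to the graph and palette of that call.

\begin{algorithm}
\caption{Procedure \textsc{Partial-Coloring}$(G,K)$}\label{alg:partial}
\begin{algorithmic}[1]
\If{$m<K$}
  \State give every edge its own color; $H\gets\emptyset$
\ElsIf{$K<8$}
  \State leave all edges uncolored; $H\gets V$
\Else
  \State compute $H_0$ by Lemma~\ref{lem:lower}, and split $G-H_0$ into $G_1,G_2$ by Lemma~\ref{lem:split}
  \State $H_i\gets$ \textsc{Partial-Coloring}$(G_i,\lfloor K/2\rfloor)$ for $i=1,2$, using disjoint palettes
  \State $H\gets H_0\cup H_1\cup H_2$ \Comment{the edges at $H_0$ are uncolored}
\EndIf
\While{$\vol(H)>mL/K$}
  \State $H\gets$ \textsc{Halve-Cover}$(H)$
\EndWhile
\State \textbf{return} $H$
\end{algorithmic}
\end{algorithm}

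\begin{lemma}[Properties of Procedure \textsc{Partial-Coloring}]\label{lem:partial}
In $O(mL^3)$ time, Procedure \textsc{Partial-Coloring} computes a partial $K$-edge-coloring, and a set of volume at most $mL/K$ that covers its uncolored edges.
\end{lemma}

\begin{proof}
We have $\Delta(G_i)\leq(K-4)/2+1<\lfloor K/2\rfloor$, so the recursive calls are legal. By induction and Theorem~\ref{thm:halve}, the set $H$ covers the uncolored edges.

We claim that $\vol(H)=O(mL/K)$ when the loop starts. This is clear in the first two cases. In the third case, let $m_i$ be the number of edges of $G_i$. By induction, $\vol_{G_i}(H_i)\leq3m_iL/K$. A vertex $v\in H_i$ is not isolated in $G_i$, so its degree in $G-H_0$ is at most $2\deg_{G_i}(v)+2\leq4\deg_{G_i}(v)$. At most $\vol_G(H_0)$ edges join $H_i$ to $H_0$. Therefore
\[
\vol_G(H)\leq3\vol_G(H_0)+4\vol_{G_1}(H_1)+4\vol_{G_2}(H_2)=O(mL/K).
\]
Hence the loop has $O(1)$ iterations, each taking $O(mL^2)$ time by Theorem~\ref{thm:halve}. The graphs on one level of the recursion are edge-disjoint, and there are at most $L$ levels.
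\end{proof}

We can now state our result for general graphs.

\begin{theorem}[$(\Delta+1)$-edge-coloring]\label{thm:general}
Let $G$ be a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$. A $(\Delta+1)$-edge-coloring of $G$ can be computed deterministically in $O(m\cdot\log^2\Delta\cdot\log n)$ time.
\end{theorem}

\begin{proof}
Run \textsc{Partial-Coloring} with $K=\Delta+1$, and then apply \textsc{Halve-Cover} until the cover is empty. The volume of the cover is an integer that starts at no more than $mL/K$, so there are $O(\log n)$ applications. Each takes $O(mL^2)$ time. The total time is $O(mL^3+mL^2\log n)$, and $L=O(\log\Delta)$.
\end{proof}

As in~\cite{EK24}, splitting the graph first trades colors for time.

\begin{corollary}[$(1+\varepsilon)\Delta$-edge-coloring]\label{cor:eps}
For $1/\Delta\leq\varepsilon\leq1$, a $(1+\varepsilon)\Delta$-edge-coloring can be computed deterministically in $O(m\cdot\log^2\varepsilon^{-1}\cdot\log n)$ time.
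\end{corollary}

\begin{proof}
Let $h=\max\{0,\lfloor\log(\varepsilon\Delta/3)\rfloor\}$, and apply Lemma~\ref{lem:split} recursively to depth $h$. In $O(m\log n)$ time this gives $2^h$ subgraphs of maximum degree at most $\Delta/2^h+2=O(1/\varepsilon)$. Color them by Theorem~\ref{thm:general}, with disjoint palettes. This uses at most $\Delta+1$ colors if $h=0$, and at most $\Delta+3\cdot2^h\leq(1+\varepsilon)\Delta$ colors otherwise.
\end{proof}

\section{Arboricity-Dependent Edge-Coloring}\label{sec:arb}

If $\Delta=O(\alpha)$, then Section~\ref{sec:general} already gives the bounds that we want. In this section we show that all other graphs can be colored optimally, and even faster. We use two known procedures. The first is the standard degeneracy orientation, and the second is the two-way degree-splitting of Elkin and Khuzman.

\begin{theorem}[Orientation and two-way splitting, see~\cite{EK24}]\label{thm:known}
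Let $G$ be a graph with $m$ edges and arboricity $\alpha$.
\begin{enumerate}
\item[(1)] An acyclic orientation of $G$ with outdegree at most $2\alpha$ can be computed deterministically in $O(m)$ time.
\item[(2)] Given any orientation of $G$, its edges can be partitioned deterministically into two parts in $O(m)$ time, so that at each vertex the two indegrees differ by at most 1, and the two outdegrees differ by at most 1.
\end{enumerate}
\end{theorem}

Subgraphs inherit the orientation. A \emph{top-down} order of an acyclically oriented graph lists the head of every edge before its tail. It can be found in linear time.

\subsection{Exact Degree-Splitting}

\begin{lemma}[Exact degree-splitting]\label{lem:exact}
Let $s$ and $D$ be positive integers with $D\geq12s$. Let $G$ have maximum degree at most $D$, and an acyclic orientation with outdegree at most $s$. In $O(m)$ time one can partition $G$ into two parts with maximum degrees at most $\lceil D/2\rceil$ and $\lfloor D/2\rfloor$, both with outdegree at most $s/2+1$.
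\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:known}(2) $\lceil\log s\rceil$ times, each time keeping only the part with fewer edges. This takes $O(m)$ time in total. In the resulting subgraph $F$, every vertex $v$ has outdegree at most 1 and indegree at least $\lfloor\indeg(v)/(2s)\rfloor$.

Split the edges outside $F$ by Theorem~\ref{thm:known}(2). Then visit the vertices top-down, and let each vertex assign its incoming edges of $F$ to the two parts. When $v$ is visited, all its other edges have been assigned, and its degrees in the two parts differ by at most 3.

At this moment at most $D-4$ edges at $v$ are assigned. Indeed, if $\deg(v)\geq D-3$, then $\indeg(v)\geq D-3-s\geq8s$, so $v$ has at least four incoming edges in $F$. Hence $v$ has degree at most $(D-1)/2\leq\lfloor D/2\rfloor$ in each part. As $\deg(v)\leq D$, it can assign its remaining edges without exceeding $\lceil D/2\rceil$ and $\lfloor D/2\rfloor$.

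The outdegree of $v$ in a part is at most $\lceil(s-1)/2\rceil+1$ if $v$ has an outgoing edge in $F$, and at most $\lceil s/2\rceil$ otherwise. Both are at most $s/2+1$.
\end{proof}

\subsection{An Arboricity-Dependent Edge-Coloring Algorithm}

Repeated exact splitting brings the outdegree down to 2. The next lemma handles this base case.

\begin{lemma}[Outdegree two]\label{lem:base}
Let $D\geq56$ be an integer. A graph with maximum degree at most $D$, given with an acyclic orientation of outdegree at most 2, can be $D$-edge-colored in $O(m)$ time.
\end{lemma}

\begin{proof}
Split the graph by Theorem~\ref{thm:known}(2) into $F_1$ and $F_2$, both with outdegree at most 1. Let $d=\lfloor D/2\rfloor-1$.

First we use $d$ colors on $F_2$. Visit the vertices top-down. Each vertex colors as many of its incoming edges of $F_2$ as it can with the colors that it misses. The tails of these edges have no colored edges yet. Let $B$ be the set of edges of $F_2$ left uncolored, and consider a vertex $v$.
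\begin{itemize}
\item If $v$ has $d$ colored edges, then $\deg_B(v)\leq\lceil D/2\rceil+1-d\leq3$, and its degree in $F_1\cup B$ is at most $D-d$.
\item Otherwise, all its incoming edges of $F_2$ are colored, and there are at most $d-1$ of them. So $\deg_B(v)\leq1$, and $v$ has at most $d$ incoming edges in $F_1$. Its degree in $F_1\cup B$ is at most $d+2\leq D-d$.
\end{itemize}

It remains to color $F_1\cup B$ with the other $D-d\geq29$ colors. From now on we consider only these edges and colors. The \emph{children} of $v$ are the tails of its incoming edges in $F_1$. Every vertex with at least five children selects five of them as a \emph{family}. The families are disjoint, and each vertex outside them forms a family by itself. A family is incident with at most 15 edges of $B$. So 29 colors suffice to color $B$ greedily, in such a way that edges incident with a common family get different colors.

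Finally, visit the vertices top-down, and color the edges from each vertex $v$ to its $p$ children. At this moment each child has at most three colored edges. The vertex $v$ has at most four, and it misses at least $\max\{p,25\}$ colors. If $p<5$, list seven of these colors and color the edges greedily.

If $p\geq5$, list $p$ of these colors. Color the edges to the children outside the selected family greedily. This is possible, since at least six listed colors are unused each time. Five children and five colors remain. Each of these children misses at least two of the five colors. Each color appears on at most one edge of $B$ incident with the family, so among any three of the children some child misses it. Hall's condition therefore holds, and a perfect matching between the five children and the five colors completes the visit. The visit takes $O(p+1)$ time.
\end{proof}

\begin{theorem}[Optimal coloring of sparse graphs]\label{thm:sparse}
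Let $G$ be a simple graph with $m$ edges, maximum degree $\Delta$ and arboricity $\alpha$. Let $s\leq2\alpha$ be the maximum outdegree of the orientation from Theorem~\ref{thm:known}(1). If $\Delta\geq112s$, and in particular if $\Delta\geq224\alpha$, then a $\Delta$-edge-coloring of $G$ can be computed deterministically in $O(m\cdot\log\alpha)$ time.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:exact} recursively to depth $J=\lceil\log s\rceil$, starting with $D=\Delta$. By induction, the parts at depth $j$ have outdegree at most $2+(s-2)/2^j$. Their degree bounds are at least $\lfloor\Delta/2^j\rfloor$, and add up to exactly $\Delta$. For $j<J$, let $x=s/2^j>1$. Then $\lfloor\Delta/2^j\rfloor\geq112x-1\geq12(x+2)$, so the lemma applies.

At depth $J$ the outdegrees are less than 3, and the degree bounds are at least $\lfloor112s/2^J\rfloor\geq56$. Color these parts by Lemma~\ref{lem:base}, with disjoint palettes. Each level of the recursion takes $O(m)$ time.
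\end{proof}

Combining the two sections gives our main result.

\begin{theorem}[Arboricity-dependent edge-coloring and trade-off]\label{thm:tradeoff}
Let $G$ be a simple graph with $n$ vertices, $m$ edges, maximum degree $\Delta$ and arboricity $\alpha$.
\begin{enumerate}
\item[(1)] A $(\Delta+1)$-edge-coloring of $G$ can be computed deterministically in $O(m\cdot\log^2\alpha\cdot\log n)$ time.
\item[(2)] For $1/\alpha\leq\varepsilon<1$, a $(\Delta+\varepsilon\alpha)$-edge-coloring of $G$ can be computed deterministically in $O(m\cdot\log^2\varepsilon^{-1}\cdot\log n)$ time.
\end{enumerate}
\end{theorem}

\begin{proof}
Compute $s$ as in Theorem~\ref{thm:sparse}. If $\Delta\geq112s$, that theorem gives both statements. Otherwise $\Delta<224\alpha$, and (1) follows from Theorem~\ref{thm:general}. For (2), apply Corollary~\ref{cor:eps} with the parameter $\varepsilon'=\max\{\varepsilon/224,\,1/\Delta\}$. The number of extra colors is at most $\varepsilon'\Delta\leq\max\{\varepsilon\alpha,1\}=\varepsilon\alpha$.
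\end{proof}

\begin{thebibliography}{BCPS23}

\bibitem[ABB$^+$25]{ABB25}
Sepehr Assadi, Soheil Behnezhad, Sayan Bhattacharya, Mart\'in Costa, Shay Solomon, and Tianyi Zhang.
\newblock Vizing's theorem in near-linear time.
\newblock In {\em STOC}, 2025. arXiv:2410.05240.

\bibitem[ABB$^+$26]{ABB26}
Sepehr Assadi, Soheil Behnezhad, Sayan Bhattacharya, Mart\'in Costa, Shay Solomon, and Tianyi Zhang.
\newblock Vizing's theorem in deterministic almost-linear time.
\newblock In {\em SODA}, 2026. arXiv:2510.12619.

\bibitem[Arj82]{Arj82}
Eshrat Arjomandi.
\newblock An efficient algorithm for colouring the edges of a graph with $\Delta+1$ colours.
\newblock {\em INFOR}, 20(2):82--101, 1982.

\bibitem[Ass24]{Ass24}
Sepehr Assadi.
\newblock Faster Vizing and near-Vizing edge coloring algorithms.
\newblock arXiv:2405.13371, 2024.

\bibitem[BCC$^+$24]{BCC24}
Sayan Bhattacharya, Din Carmon, Mart\'in Costa, Shay Solomon, and Tianyi Zhang.
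\newblock Faster $(\Delta+1)$-edge coloring: Breaking the $m\sqrt n$ time barrier.
\newblock arXiv:2405.15449, 2024.

\bibitem[BCPS23]{BCPS23}
Sayan Bhattacharya, Mart\'in Costa, Nadav Panski, and Shay Solomon.
\newblock Density-sensitive algorithms for $(\Delta+1)$-edge coloring.
\newblock arXiv:2307.02415, 2023.

\bibitem[BCSZ24]{BCSZ24}
Sayan Bhattacharya, Mart\'in Costa, Shay Solomon, and Tianyi Zhang.
\newblock Even faster $(\Delta+1)$-edge coloring via shorter multi-step Vizing chains.
\newblock arXiv:2410.12479, 2024.

\bibitem[COS01]{COS01}
Richard Cole, Kirstin Ost, and Stefan Schirra.
\newblock Edge-coloring bipartite multigraphs in $O(E\log D)$ time.
\newblock {\em Combinatorica}, 21(1):5--12, 2001.

\bibitem[CRV23]{CRV23}
Aleksander Christiansen, Eva Rotenberg, and Juliette Vlieghe.
\newblock Sparsity-parameterised dynamic edge colouring.
\newblock arXiv:2311.10616, 2023.

\bibitem[DHZ19]{DHZ19}
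Ran Duan, Haoqing He, and Tianyi Zhang.
\newblock Dynamic edge coloring with improved approximation.
\newblock In {\em SODA}, pages 1937--1945, 2019.

\bibitem[EK24]{EK24}
Michael Elkin and Ariel Khuzman.
\newblock Deterministic simple $(\Delta+\varepsilon\alpha)$-edge-coloring in near-linear time.
\newblock arXiv:2401.10538, 2024.

\bibitem[FM26]{FM26}
Jeremy T. Fineman and Seyed Ali Mohammadi.
\newblock More efficient parallel $(\Delta+1)$-edge coloring.
\newblock arXiv:2609.35693, 2026.

\bibitem[GHY26]{GHY26}
Jeff Giliberti, MohammadTaghi Hajiaghayi, and Changki Yun.
\newblock Parallel edge coloring in square-root depth.
\newblock arXiv:2611.38343, 2026.

\bibitem[GNK$^+$85]{GNK85}
Harold N. Gabow, Takao Nishizeki, Oded Kariv, Daniel Leven, and Osamu Terada.
\newblock Algorithms for edge-coloring graphs.
\newblock Technical report, 1985.

\bibitem[Hol81]{Hol81}
Ian Holyer.
\newblock The NP-completeness of edge-coloring.
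\newblock {\em SIAM Journal on Computing}, 10(4):718--720, 1981.

\bibitem[Kow24]{Kow24}
{\L}ukasz Kowalik.
\newblock Edge-coloring sparse graphs with $\Delta$ colors in quasilinear time.
\newblock arXiv:2401.13839, 2024.

\bibitem[Sin19]{Sin19}
Corwin Sinnamon.
\newblock Fast and simple edge-coloring algorithms.
\newblock arXiv:1907.03201, 2019.

\bibitem[Viz64]{Viz64}
Vadim G. Vizing.
\newblock On an estimate of the chromatic class of a $p$-graph.
\newblock {\em Diskret. Analiz}, 3:25--30, 1964.

\bibitem[ZNN96]{ZNN96}
Xiao Zhou, Shin-ichi Nakano, and Takao Nishizeki.
\newblock Edge-coloring partial $k$-trees.
\newblock {\em Journal of Algorithms}, 21(3):598--617, 1996.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:split}}\label{app:split}

Join a new vertex to every vertex of odd degree. In each component, compute an Euler tour, starting at the new vertex if the component contains it. Assign the edges of each tour alternately to the two parts. Every passage through a vertex adds one to its degree in each part. So the two degrees of a vertex are equal, except at the start of a tour, where they differ by at most 2. Now delete the new vertex. Each of its neighbors loses one edge, and none of them started a tour. Hence the two degrees differ by at most 2 at every vertex. All steps take linear time.\qed

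\section{Data Structures}\label{app:ds}

\paragraph{Finding an edge by its color.}
We use a table $A$ indexed by a vertex and a color. Whenever an edge $e$ receives a color $c$, we write $e$ in $A[v,c]$ for both of its endpoints $v$. (A flip first uncolors its component and then recolors it.) To find the edge of color $c$ at $v$, read $A[v,c]$ and check whether it names an edge at $v$ whose current color is $c$. If it does not, then $c$ is missing at $v$. This takes constant time, and is correct whatever the table contained initially. One table therefore serves all the calls of \textsc{Halve-Cover}, each of which enters its own colored edges in $O(m)$ time. The dummy edges of Lemma~\ref{lem:spread} are entered at their original endpoints in the same way.

\paragraph{Finding an available slot.}
A reservation of $(v,c)$ is recorded with the uncolored edge that holds it. This edge is written in $A[v,c]$ and checked in the same manner. Each vertex $v$ keeps a doubly linked list of its available colors among $1,\dots,\deg(v)+1$, with an array of pointers into the list. Every edge at $v$ uses or reserves at most one color at $v$, so the list is never empty. The lists take $O(m)$ time to build and constant time to update.

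\paragraph{Tracks and counters.}
Every edge of a stored track points to the track and to its position on it. Marks are erased at the end of each round. For each color $a$ we keep $N_a$, $Z_a$, and $H_a$ as a doubly linked list, with an array of $K$ pointers at each hub. A round works with a copy of $H_a$. Since $|H|\leq S$, these structures take $O(KS)$ time to build. Creating, destroying, reserving or releasing a slot costs constant time. When $f_u$ changes, we update the contribution of $u$ to all the colors in $O(K)$ time.

\paragraph{Space.}
In our algorithm $KS=O(mL)$, so all structures other than $A$ use $O(mL)$ space. The table can be replaced by a balanced search tree at each vertex, holding its used and reserved colors. This takes $O(m)$ space and multiplies the running time by $O(\log K)$.

\end{document}
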